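\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Proposition}[theorem]{Proposition}
\newtheorem{Definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\pr}{pr}

\title{Horocycle flows at prime and polynomial times\\ on typical compact surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Conjectures of Margulis and Shah predict that every horocycle orbit on a compact hyperbolic surface equidistributes when it is sampled at the primes, or at the values of a polynomial. We prove this for the primes, with a power saving, for all surfaces outside a subset of Teichm\"uller space of Hausdorff dimension zero. These surfaces also satisfy M\"obius disjointness with a power saving. For almost every surface of genus $g\geq 3$ we prove it for all polynomials of degree less than $g$, and so in particular for the squares. Both results hold with an arbitrary fixed bounded weight.
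\end{abstract}

\section{Introduction}
Let $G=\mathrm{PSL}_2(\R)$, and let $X=\Gamma\backslash G$ be the unit tangent bundle of a compact hyperbolic surface. The horocycle and geodesic flows on $X$ are given by right multiplication by
$$u_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad a_\tau=\begin{pmatrix}e^{-\tau/2}&0\\0&e^{\tau/2}\end{pmatrix};\qquad\text{thus } u_ta_\tau=a_\tau u_{e^\tau t}.$$
The horocycle flow has zero entropy and is uniquely ergodic \cite{Fur}. It is a model case of Sarnak's M\"obius disjointness conjecture \cite{Sar}: Bourgain, Sarnak and Ziegler \cite{BSZ} proved that
\begin{equation}\label{Eq BSZ}
\frac1N\sum_{n\leq N}\mu(n)f(xu_n)=o(1)\quad\text{for all } f\in\mathcal C(X)\text{ and } x\in X.
\end{equation}
Their proof uses Ratner's theorems and gives no rate. Algom and Wang \cite{AW} showed that no rate is possible in the class of all zero entropy systems, and they pointed to the main reason for wanting one in a given system: fast decay is closely tied to a prime number theorem. For horocycle flows such a theorem is a well known open problem. Conjectures that go back to Margulis \cite{Mar} and Shah \cite{Sha} (see also Sarnak and Ubis \cite{SU}) assert that for \emph{every} $x\in X$ and every non-constant polynomial $P$,
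\begin{equation}\label{Eq conjecture}
(xu_p)_{p\text{ prime}}\quad\text{and}\quad (xu_{P(n)})_{n\geq1}\quad\text{equidistribute in } X.
\end{equation}

In this paper we prove a power rate in \eqref{Eq BSZ}, the first half of \eqref{Eq conjecture}, and the second half in low degree, for typical surfaces. Let $\cT_g$ be the Teichm\"uller space of closed surfaces of genus $g$, and let $X_b$ be the unit tangent bundle of $b\in\cT_g$. Fix a left invariant Riemannian metric on $G$. We write $\|f\|$ for the sum of the supremum norm and the Lipschitz constant of $f$, and $\Lip_0(X)$ for the space of Lipschitz functions with zero mean for the Haar probability measure. The letter $p$ always denotes a prime.

\begin{theorem}\label{Main}
\begin{enumerate}
\item Let $g\geq2$. For every $b\in\cT_g$ outside a set of Hausdorff dimension zero there are $c,C>0$ such that, for all $x\in X_b$, $f\in\Lip_0(X_b)$ and $N\geq1$,
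$$\Big|\sum_{p\leq N}f(xu_p)\Big|+\Big|\sum_{n\leq N}\mu(n)f(xu_n)\Big|\leq C\|f\|N^{1-c}.$$
\item Let $g\geq3$. Lebesgue almost every $b\in\cT_g$ has the following property. For every $P\in\mathbb Z[t]$ with positive leading coefficient and $1\leq\deg P<g$ there are $c,C>0$ such that, for all $x\in X_b$, $f\in\Lip_0(X_b)$ and $N\geq 1$,
$$\Big|\sum_{n\leq N}f(xu_{P(n)})\Big|+\Big|\sum_{p\leq N}f(xu_{P(p)})\Big|+\Big|\sum_{n\leq N}\mu(n)f(xu_{P(n)})\Big|\leq C\|f\|N^{1-c}.$$
\end{enumerate}
\end{theorem}

As there are $\gg N/\log N$ primes up to $N$, each of these bounds along primes gives equidistribution. In particular, on almost every surface of genus at least three, every horocycle orbit equidistributes along the primes, the squares, and the squares of the primes.

Let us compare this with earlier work. To our knowledge, \eqref{Eq conjecture} was not known for any lattice, either for the primes or for a single polynomial of degree at least two. It holds for almost every $x$ by theorems of Bourgain \cite{Bou} and Wierdl \cite{Wie}, and Katz \cite{Kat} bounded the dimension of the exceptional set for sparse averages of this kind. For every $x$, Venkatesh \cite{Ven} proved equidistribution along $n^{1+\delta}$ for small $\delta>0$; the range was made independent of the surface by Tanis and Vishe \cite{TV}, and extended to $\delta<1/13$ by Flaminio, Forni and Tanis \cite{FFT}. Sarnak and Ubis \cite{SU} showed that non-periodic prime orbits on the modular surface are dense in a set of positive measure. Forni, Kanigowski and Radziwi\l\l{} \cite{FKR} proved equidistribution along products of two primes for cocompact arithmetic lattices and for the modular group. Kanigowski and Radziwi\l\l{} \cite{KR} obtained density along $n^{2-\delta}$ in non-compact quotients. We refer to \cite{KLR} for a list of zero entropy systems that satisfy a prime number theorem. Our results have clear limits: they do not exhibit an explicit surface, they do not treat surfaces with cusps, and they do not reach polynomials of degree $g$ or more.

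Theorem \ref{Main} follows from two statements in which arithmetic plays no role. The first concerns an arbitrary sequence of weights.

\begin{theorem}\label{Dense}
Let $g\geq2$ and let $(w_n)$ be a sequence of complex numbers. For $x\in X_b$ consider the estimate
\begin{equation}\label{Eq weights}
\Big|\sum_{n\leq N}w_nf(xu_n)\Big|\leq C\|f\|\,N^{1/2-c}\Big(\sum_{n\leq 2N}|w_n|^2\Big)^{1/2}\quad\text{for all } f\in\Lip_0(X_b),\ N\geq1.
\end{equation}
\begin{enumerate}
\item For every $b\in\cT_g$ outside a set of Hausdorff dimension zero, there are $c,C>0$ such that \eqref{Eq weights} holds for all $x\in X_b$.
\item For every $b\in\cT_g$, and every $x\in X_b$ outside a set of Hausdorff dimension at most $1$, there are $c,C>0$ such that \eqref{Eq weights} holds.
\end{enumerate}
\end{theorem}

This is a counterpart to \cite[Theorem 1.2]{AW}, where a zero entropy system is built that correlates at a prescribed slow rate with every bounded sequence whose absolute values do not average to zero. The exceptional sets depend on $(w_n)$, and the choice $w_n=f(xu_n)$ shows that they cannot be omitted. Part (2) applies to every surface, including the arithmetic ones. For the primes, no better bound on the dimension is possible short of proving the conjecture: if the prime orbit of $x$ does not equidistribute, then neither does that of $xu_t$. The second statement concerns sparse times.

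\begin{theorem}\label{Sparse}
Let $g\geq3$ and $1\leq q<g-\frac23$. Let $(t_n)$ be real numbers with $t_{n+1}-t_n\asymp n^{q-1}$ for all large $n$, and let $|w_n|\leq1$. Then for almost every $b\in\cT_g$ there are $c,C>0$ such that
$$\Big|\sum_{n\leq N}w_nf(xu_{t_n})\Big|\leq C\|f\|N^{1-c}\quad\text{for all } x\in X_b,\ f\in\Lip_0(X_b),\ N\geq1.$$
\end{theorem}

To deduce Theorem \ref{Main}, take for $w_n$ the constant $1$, the indicator function of the primes, or $\mu(n)$. For part (2) take $t_n=P(n)$, and note that there are countably many $P$.

We now outline the proofs. We assemble the spaces $X_b$, for $b$ in a ball, into one compact manifold $\cM$. After renormalizing by the geodesic flow, an orbit segment of length $N$ is labelled by a point $z\in\cM$, which matters up to distance $1/N$. Moving $z$ by a small vector $v$ reparametrizes the segment: the time $Ns$ becomes $Ns+NV_v(s)$. If $v$ does not change the surface then $V_v$ is a quadratic polynomial, and this is the shearing phenomenon of Ratner \cite{Rat1}. If $v$ changes the surface then $V_v$ is a rough function, essentially the derivative of the boundary conjugacy (compare \cite{McM}).

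For Theorem \ref{Dense}, mixing shows that two segments are nearly orthogonal if the distance between their labels lies between $N^{-1+o(1)}$ and $N^{-1+\delta_0}$. So the labels of the segments that correlate with a given weight form small, well separated clusters. Our main observation is that this narrow gap can be used repeatedly. The clusters remain distinct when we pass to subsegments of length $N^{1-\delta_0/4}$, and there the gap applies again. After boundedly many steps there is room for only $N^\eps$ clusters. The idea that a typical member of a family is disjoint from any fixed system is due, for interval exchanges, to Chaika \cite{Cha}. Polynomially effective disjointness results for horocycle flows over arithmetic lattices follow from the work of Lindenstrauss, Mohammadi and Wang \cite{LMW}, whose methods we do not need.

For Theorem \ref{Sparse} we prove a large deviation bound. On a small ball of labels, the sparse sum is a superposition of plane waves in $v$. The roughness of $V_v$ makes the frequencies of products of $3g-2$ such waves essentially distinct. Orthogonality then shows that the bad labels have measure less than $N^{-3}$, which is what a single bad orbit on each surface would occupy. The use of overlaps of Fourier supports is in the style of C\'ordoba \cite{Cor}, and the martingale of slopes of a Zygmund function is a classical tool, see Makarov \cite{Mak}.

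\section{Proof of Theorem \ref{Dense}}

\subsection{Preliminaries}
Let $\Pi$ be the fundamental group of the closed surface of genus $g$, let $\mathfrak g$ be the Lie algebra of $G$, and put $D=6g-6$, $d=6g-3$. We cover $\cT_g$ by countably many closed coordinate balls $B\subset\R^D$, on a neighbourhood of each of which the points $b$ are given by discrete faithful representations $\rho_b:\Pi\to G$ that depend smoothly on $b$. It suffices to prove Theorems \ref{Dense} and \ref{Sparse} over one such $B$, and for real $f$. Implied constants may depend on $B$. We use two classical facts, see Weil \cite{Weil1,Weil2}.
\begin{enumerate}
\item[(W1)] The action $\gamma(b,h)=(b,\rho_b(\gamma)h)$ of $\Pi$ on $B\times G$ is free and properly discontinuous. The quotient $\cM$ is a compact $d$-dimensional manifold with boundary, and $\pr:\cM\to B$ is a smooth fibre bundle with fibres $X_b$.
\item[(W2)] The tangent space of $\cT_g$ embeds in $H^1(\Pi,\mathfrak g)$. That is, if $\beta\in\R^D$ and $Y\in\mathfrak g$ satisfy $(\partial_\beta\rho_b(\gamma))\rho_b(\gamma)^{-1}=Y-\Ad(\rho_b(\gamma))Y$ for all $\gamma\in\Pi$, then $\beta=0$.
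\end{enumerate}
The group $G$ acts on $\cM$ on the right, and its orbits are the fibres. We write $vh$ for the image of a tangent vector $v$ under $h\in G$. The action identifies the vertical tangent spaces with $\mathfrak g$. After choosing a smooth complement to the vertical subbundle, we write each tangent vector as $v=(\beta,\zeta)\in\R^D\oplus\mathfrak g$, where $\beta=\beta(v)$ is its projection to $B$. At a point $z\in\cM$ we then have
\begin{equation}\label{Eq cocycle}
(\beta,\zeta)h=\big(\beta,\ \Ad(h^{-1})\zeta+\Theta(z,h)\beta\big)
\end{equation}
for a smooth function $\Theta$ with values in $\mathrm{Hom}(\R^D,\mathfrak g)$. Write $\zeta=\zeta^+U+\zeta^0A+\zeta^-U^-$, where $u_t=\exp(tU)$, $a_\tau=\exp(\tau A)$, and $U^-$ is the transpose of $U$. The map $\Ad(a_\tau^{-1})$ multiplies these coordinates by $e^\tau$, $1$ and $e^{-\tau}$. The Euclidean norm in the coordinates $(\beta,\zeta^+,\zeta^0,\zeta^-)$ defines a Riemannian distance $\dist$ on $\cM$. Since the bundle is smoothly trivial over $B$, the metric of each fibre is uniformly comparable to $\dist$, and the fibre averages of a Lipschitz function on $\cM$ are Lipschitz in $b$.

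Our only dynamical input is the following standard result.

\begin{theorem}[Ratner \cite{Rat2}, Burger \cite{Bur}]\label{Mixing}
There is $\kappa\in(0,1]$ such that for all $b\in B$, Lipschitz $\varphi,\psi$ on $X_b$, $x\in X_b$, $t\in\R$ and $L\geq1$,
\begin{gather*}
\int\varphi(y)\psi(yu_t)\,dy=\int\varphi\int\psi+O\big(\|\varphi\|\|\psi\|(1+|t|)^{-\kappa}\big),\\
\frac1L\int_0^L\varphi(xu_s)\,ds=\int\varphi+O\big(\|\varphi\|L^{-\kappa}\big).
\end{gather*}
\end{theorem}
The constants are uniform because the first eigenvalue of the Laplacian and the injectivity radius are bounded below on $B$. The versions for Lipschitz functions follow from those for Sobolev functions by smoothing.

Let $\cF$ be the set of $1$-Lipschitz functions $\cM\to[-1,1]$ that have mean zero on every fibre. The next Lemma reduces all our estimates to a small number of them.

\begin{Lemma}\label{Observables}
For $\theta\in(0,1]$ there is a set $\cF_\theta\subset\cF$ with $O(\theta^{-d})$ elements and the following property. Let $\nu$ be a complex measure of total variation at most $1$ on a fibre $X_b$. If $|\nu(f)|\geq\theta$ for some real $f\in\Lip_0(X_b)$ with $\|f\|\leq1$, then $|\nu(\varphi)|\gg\theta^{d+2}$ for some $\varphi\in\cF_\theta$.
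\end{Lemma}
\begin{proof}
Take a partition of unity on $\cM$ by $O(\theta^{-d})$ functions $\chi_i$, with Lipschitz constants $O(1/\theta)$ and supports of diameter a small multiple of $\theta$. There are numbers $|f_i|\leq1$ with $|f-\sum f_i\chi_i|\leq\theta/4$ on $X_b$. Let $\chi_i^0$ be $\chi_i$ minus its fibre average. As $f$ has mean zero, $|f-\sum f_i\chi_i^0|\leq\theta/2$ on $X_b$, so $|\nu(\chi_i^0)|\gg\theta^{d+1}$ for some $i$. Let $\cF_\theta$ consist of the functions $c\theta\chi_i^0$, for a small constant $c$.
\end{proof}

\subsection{Comparing nearby orbits}
Put $\omega(r)=r\log(2+1/r)$ and $\Theta(z)=\Theta(z,a_1)$. For $v=(\beta,\zeta)\in T_z\cM$ define
$$\Lambda(v)=\zeta^++\sum_{j\geq0}e^{-j-1}\big(\Theta(za_j)\beta\big)^+.$$

\begin{Lemma}\label{Growth}
Let $v=(\beta,\zeta)$ and $\tau\geq0$.
\begin{enumerate}
\item We have $va_\tau=e^\tau\Lambda(v)U+O((1+\tau)|v|)$, and so $\Lambda(va_\tau)=e^\tau\Lambda(v)$. The $U^-$ coordinate of $va_\tau$ is $O(|\beta|+e^{-\tau}|v|)$.
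\item On $\cM$, the maps $a_{\pm\tau}$ are $O(e^\tau)$-Lipschitz and $u_t$ is $O(1+t^2)$-Lipschitz.
\item The coefficients of $\Lambda$ at $z$ and at $z'$ differ by $O(\omega(\dist(z,z')))$.
\end{enumerate}
\end{Lemma}
\begin{proof}
By \eqref{Eq cocycle}, for an integer $n\geq 0$ the vertical part of $va_n$ is
$$\Ad(a_n^{-1})\zeta+\sum_{j<n}\Ad(a_{n-1-j}^{-1})\Theta(za_j)\beta.$$
Reading off the three coordinates gives (1) for integers. The general case follows, since $Ua_\tau=e^\tau U$ and the maps $a_\tau$, $0\leq\tau\leq 1$, have bounded derivatives. Part (2) follows from (1) and the Cartan decomposition of $G$. By (2), $\Theta(za_j)-\Theta(z'a_j)\ll\min(1,e^j\dist(z,z'))$, and summing over $j$ gives (3).
\end{proof}

\begin{Definition}
For $v\in T\cM$ and $s\in[-1,2]$ we put $V_v(s)=\Lambda(vu_s)$.
\end{Definition}

The function $V_v$ is linear in $v$. We record three of its properties. First, if $v\in T_z\cM$ and $v'\in T_{z'}\cM$ are compared in the coordinates $(\beta,\zeta)$, then by Lemma \ref{Growth}
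\begin{equation}\label{Eq continuity}
|V_v(s)-V_{v'}(s')|\ll|v-v'|+|v|\,\omega\big(\dist(z,z')+|s-s'|\big).
\end{equation}
Secondly, for vertical vectors,
\begin{equation}\label{Eq vertical}
V_{(0,\zeta)}(s)=(\Ad(u_s^{-1})\zeta)^+=\zeta^+-\zeta^0s-\zeta^-s^2.
\end{equation}
Thirdly, let $I=[s_0,s_0+e^{-\tau}]\subset[0,1]$ and put $v_I=vu_{s_0}a_\tau$. Since $u_{e^{-\tau}s}a_\tau=a_\tau u_s$, Lemma \ref{Growth} gives
\begin{equation}\label{Eq selfsimilar}
V_v(s_0+|I|s)=|I|\,V_{v_I}(s),\qquad\beta(v_I)=\beta(v),\qquad|v_I|\gg|I||v|.
\end{equation}

Cover $\cM$ by finitely many smooth charts with convex images, so that for some $r_0>0$ each ball of radius $r_0$ lies in one of them. Fix $z\in\cM$ and such a chart for its ball. If $\dist(z,z')\leq r_0$, let $c:[0,1]\to\cM$ be the straight segment from $z$ to $z'$ in the chart, and put $v(z')=c'(0)\in T_z\cM$. The map $z'\mapsto v(z')$ is uniformly bi-Lipschitz onto its image, and $v(z)=0$.

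\begin{Lemma}\label{Shadowing}
Let $\ell,R\geq1$ and $\dist(z,z')\leq\min(r_0,Re^{-\ell})$. Then for $v=v(z')$ and $s\in[0,1]$,
$$\dist\big(z'u_sa_\ell,\ zu_sa_\ell\,u_{e^\ell V_v(s)}\big)\ll\ell R^2e^{-\ell}.$$
\end{Lemma}
\begin{proof}
Let $v_\lambda=c'(\lambda)$, so that $v_\lambda=v+O(|v|^2)$ in coordinates. By Peano's theorem the equation $s'(\lambda)=-V_{v_\lambda}(s(\lambda))$ has a solution on $[0,1]$ with $s(1)=s$. It stays within $O(|v|)$ of $s$ (we may assume that $r_0$ is small). The curve $\lambda\mapsto c(\lambda)u_{s(\lambda)}$ has velocity $v_\lambda u_{s(\lambda)}+s'(\lambda)U$, which has norm $O(|v|)$ and is annihilated by $\Lambda$. By Lemma \ref{Growth}, the image of this curve under $a_\ell$ has length $O(\ell|v|)$. That image joins $zu_{s(0)}a_\ell$ to $z'u_sa_\ell$. Finally $zu_{s(0)}a_\ell=zu_sa_\ell u_{e^\ell(s(0)-s)}$, and by \eqref{Eq continuity}
$$s(0)-s=\int_0^1V_{v_\lambda}(s(\lambda))\,d\lambda=V_v(s)+O(|v|\omega(|v|))=V_v(s)+O(\ell R^2e^{-2\ell}).\qedhere$$
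\end{proof}

The next Lemma is where we use that the surface really changes with $b$.

\begin{Lemma}\label{Nondegenerate}
There are $c_0,\alpha>0$ and $m_0\geq2$ such that for every non-zero $v\in T\cM$:
\begin{enumerate}
\item For every integer $m\geq m_0$ there is $0\leq j<m$ with $|V_v|\geq c_0|v|$ on $[\frac jm,\frac{j+1}m]$.
\item For every $t>0$, the set of $s\in[0,1]$ with $|V_v(s)|\leq t|v|$ has measure $O(t^\alpha)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
We first show that if $V_v$ vanishes on $[0,1]$ then $v=0$. Let $v$ lie over $b$, let $\beta=\beta(v)$, and lift everything to $B\times G$. For $Y\in\mathfrak g$ and $h\in G$ let $v_Y(h)$ be the velocity at $\lambda=0$ of the curve $(b+\lambda\beta,\exp(\lambda Y)h)$. Then $v_Y(h)h'=v_Y(hh')$, and $v=v_{Y_0}(h_0)$ for some $Y_0,h_0$. An element $\gamma\in\Pi$ maps $v_Y(h)$ to $v_{\gamma*Y}(\rho_b(\gamma)h)$, where
$$\gamma*Y=\Ad(\rho_b(\gamma))Y+(\partial_\beta\rho_b(\gamma))\rho_b(\gamma)^{-1}.$$
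Let $G$ act on the circle $\R\cup\{\infty\}$ by M\"obius maps, and put
$$Z(Y)=\{h\cdot0:\ \Lambda(v_Y(h))=0\}.$$
By Lemma \ref{Growth}, $\Lambda(v_Y(h))=0$ if and only if $|v_Y(h)a_\tau|=o(e^\tau)$ as $\tau\to\infty$. This condition depends only on $h\cdot0$, because $a_\tau^{-1}h'a_\tau$ stays bounded when $h'$ is lower triangular. We have $Z(\gamma*Y)=\rho_b(\gamma)Z(Y)$. Moreover, if $h\cdot0\in Z(Y)\cap Z(Y')$, then the vertical vector $\Ad(h^{-1})(Y-Y')$ is lower triangular, so the one-parameter group generated by $Y-Y'$ fixes $h\cdot 0$. Hence $Y=Y'$ whenever $Z(Y)\cap Z(Y')$ contains an arc.

Now $V_v(s)=\Lambda(v_{Y_0}(h_0u_s))$, so $Z(Y_0)$ contains the open arc $J=h_0\cdot(0,1)$. The arcs $\rho_b(\gamma)J$ cover the circle, as a lattice acts minimally on it. If $\rho_b(\gamma)J$ meets $\rho_b(\gamma')J$ then $\gamma*Y_0=\gamma'*Y_0$. The circle is connected, so $\gamma*Y_0=Y_0$ for all $\gamma$. By (W2) we get $\beta=0$, and then $v=0$ by \eqref{Eq vertical}.

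By \eqref{Eq continuity}, the functions $V_v$ with $|v|=1$ form a compact subset of $\mathcal C[0,1]$. We have just seen that it does not contain $0$, and (1) follows. For (2), fix $m=m_0$ and apply (1) to the vectors $v_I$ in \eqref{Eq selfsimilar}. Every $m$-adic interval $I$ then has a child on which $|V_v|\geq c_1|I|^2|v|$, for a constant $c_1>0$. So the set where $|V_v|<c_1m^{-2r}|v|$ has measure at most $(1-1/m)^r$, for every integer $r\geq0$.
\end{proof}

\subsection{Counting the orbits that correlate with a given function}
Fix $f\in\cF$; no constant below depends on it. For $z\in\cM$ and $\ell\geq0$ define
$$F_{z,\ell}(s)=f(zu_sa_\ell),\qquad s\in[0,1].$$
This is $f$ along the horocycle segment of length $e^\ell$ that starts at $za_\ell$.

\begin{Lemma}\label{Gap}
There are $\delta_0\in(0,1)$ and $\alpha_0,C_0>0$ such that if $\dist(z,z')=Re^{-\ell}$ with $1\leq R\leq e^{\delta_0\ell}$, then
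$$\Big|\int_0^1F_{z,\ell}\,F_{z',\ell}\Big|\leq C_0R^{-\alpha_0}.$$
\end{Lemma}
\begin{proof}
Take $\delta_0=\kappa/12$. We may assume that $\ell$ is large. Put $v=v(z')$ and $t(s)=e^\ell V_v(s)$. Then $|t(s)|\ll R$, and $|t(s)-t(s')|\ll R|s-s'|^{1/2}$ by \eqref{Eq continuity}. Cut $[0,1]$ into $\lceil e^{\ell/2}\rceil$ equal intervals. On each such interval $I$ we have $t(s)=t_I+O(Re^{-\ell/4})$ for a constant $t_I$. Let $\varphi_I(x)=f(x)f(xu_{t_I})$, so that $\|\varphi_I\|\ll R^2$. By Lemma \ref{Shadowing},
$$F_{z,\ell}(s)F_{z',\ell}(s)=\varphi_I(zu_sa_\ell)+O(R^2e^{-\ell/4})\qquad(s\in I).$$
As $s$ ranges over $I$, the point $zu_sa_\ell$ runs over a horocycle segment of length $\asymp e^{\ell/2}$ in the fibre of $z$. We apply both parts of Theorem \ref{Mixing} and sum over $I$, to get
$$\Big|\int_0^1F_{z,\ell}\,F_{z',\ell}\Big|\ll\int_0^1(1+|t(s)|)^{-\kappa}\,ds+R^2e^{-\kappa\ell/4}.$$
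The last term is at most $1/R$. Since $e^\ell|v|\asymp R$, Lemma \ref{Nondegenerate} shows that $|t(s)|\geq R^{1/2}$ outside a set of measure $O(R^{-\alpha/2})$. The Lemma follows.
\end{proof}

For $\theta\in(0,1]$ let $M(\ell,\theta)$ be the largest cardinality of an $e^{-\ell}$-separated set $Z\subset\cM$ for which there is $W\in L^2[0,1]$ with
\begin{equation}\label{Eq correlate}
\|W\|_2\leq1\quad\text{and}\quad\Big|\int_0^1WF_{z,\ell}\Big|\geq\theta\quad\text{for all } z\in Z.
\end{equation}
Trivially $M(\ell,\theta)\ll e^{d\ell}$. The following Proposition is the heart of Theorem \ref{Dense}.

\begin{Proposition}\label{Count}
For every $\eps>0$ there is $C_\eps$ such that $M(\ell,\theta)\leq C_\eps\theta^{-C_\eps}e^{\eps\ell}$ for all $\ell\geq0$ and $\theta\in(0,1]$.
\end{Proposition}
\begin{proof}
Put $m=\lceil e^{\delta_0\ell/4}\rceil$ and $\ell'=\ell-\log m$. We claim that there are constants $C,\ell_0$ with
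\begin{equation}\label{Eq recursion}
M(\ell,\theta)\leq C\theta^{-C}M(\ell',\theta/2)\qquad(\ell\geq\ell_0).
\end{equation}
Since $\ell'\leq(1-\delta_0/4)\ell$, after $O_\eps(1)$ applications of \eqref{Eq recursion} the first argument is below $\max(\ell_0,\eps\ell/d)$, and the trivial bound completes the proof. To prove \eqref{Eq recursion}, let $Z$ and $W$ be as in \eqref{Eq correlate}.

\smallskip
\emph{Step 1: thinning out $Z$.} Put $r=\frac12e^{-\ell+\delta_0\ell}$. Choose $R_0\geq 1$ with $C_0R_0^{-\alpha_0}\leq\theta^2/2$ and $R_0\ll\theta^{-2/\alpha_0}$. Consider the points of $Z$ in some closed ball of radius $r$, and let $Y$ be a maximal $R_0e^{-\ell}$-separated subset of them. For suitable complex numbers $\epsilon_z$ of modulus one, Cauchy--Schwarz and Lemma \ref{Gap} give
$$\theta^2|Y|^2\leq\Big\|\sum_{z\in Y}\epsilon_zF_{z,\ell}\Big\|_2^2\leq|Y|+\frac{\theta^2}2|Y|^2.$$
So $|Y|\leq2\theta^{-2}$, and the ball contains $O(R_0^d\theta^{-2})$ points of $Z$. Therefore $Z$ has an $r$-separated subset $Z_1$ with $|Z_1|\gg\theta^{O(1)}|Z|$.

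\smallskip
\emph{Step 2: passing to a subsegment.} For $0\leq j<m$ put $W_j(s)=W((j+s)/m)$ and $z_j=zu_{j/m}a_{\log m}$. Then $F_{z,\ell}((j+s)/m)=F_{z_j,\ell'}(s)$. Let $c(z,j)\in[0,1]$ be the quotient of $|\int W_jF_{z_j,\ell'}|$ by $\|W_j\|_2$, or $0$ if $W_j=0$. For $z\in Z_1$,
$$\theta\leq\frac1m\sum_j\|W_j\|_2\,c(z,j)\leq\Big(\frac1m\sum_jc(z,j)^2\Big)^{1/2}.$$
So $c(z,j)\geq\theta/2$ for at least $\theta^2m/2$ values of $j$. It follows that for some $j$ this inequality holds for at least $\theta^2|Z_1|/2$ points $z\in Z_1$. By Lemma \ref{Growth}, the corresponding points $z_j$ are at mutual distance $\gg r/m$. For large $\ell$ this exceeds $me^{-\ell}=e^{-\ell'}$. Hence $\theta^2|Z_1|/2\leq M(\ell',\theta/2)$, which proves \eqref{Eq recursion}.
\end{proof}

\subsection{Conclusion of the proof}
For $N\geq3$ and $\theta\in(0,1]$, let $E(N,\theta)$ be the set of $x\in\cM$ such that
$$\Big|\sum_{n\leq N'}w_nf(xu_n)\Big|>\theta N^{1/2}\Big(\sum_{n\leq N}|w_n|^2\Big)^{1/2}$$
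for some $N'\leq N$ and some real $f\in\Lip_0(X_{\pr(x)})$ with $\|f\|\leq1$.

\begin{Lemma}\label{Cover}
For every $\eps>0$ there is $A_\eps\geq1$ such that $E(N,\theta)a_{-\log N}$ can be covered by at most $A_\eps\theta^{-A_\eps}N^\eps$ balls of radius $1/N$.
\end{Lemma}
\begin{proof}
We may assume that $\sum_{n\leq N}|w_n|^2=N$, so that $\sum_{n\leq N}|w_n|\leq N$. Changing $N'$ by at most $\theta^2N/4$ changes the sum by at most $\theta N/2$. So, at the cost of halving $\theta$, we may restrict $N'$ to $O(\theta^{-2})$ values. By Lemma \ref{Observables}, each $x\in E(N,\theta)$ then satisfies
$$\Big|\frac1N\sum_{n\leq N'}w_nf(xu_n)\Big|\geq2\theta_1,\qquad\theta_1\asymp\theta^{d+2},\quad\theta_1\leq1,$$
for one of $O(\theta^{-d-2})$ pairs $(N',f)$ with $f\in\cF$. Fix such a pair. Put $\ell=\log N$ and $z=xa_{-\ell}$, so that $f(xu_{Ns})=F_{z,\ell}(s)$. The function
$$W(s)=\theta_1^{-1}\sum_{n\leq N'}w_n1_{[n-\theta_1,n]}(Ns)$$
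has $\|W\|_2^2\leq1/\theta_1$. Since $f$ is $1$-Lipschitz along orbits, $|\int WF_{z,\ell}|\geq\theta_1$. So a maximal $1/N$-separated set of such points $z$ has at most $M(\ell,\theta_1^{3/2})$ elements. Now apply Proposition \ref{Count}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Dense}]
Fix $\eps>0$, put $c=\eps/A_\eps$, and let $E_N=E(N,N^{-c})$, where $N$ ranges over the powers of $2$. By Lemma \ref{Cover}, $E_Na_{-\log N}$ is covered by $O_\eps(N^{2\eps})$ balls of radius $1/N$. If $x$ lies in no $E_N$ with $N\geq N_0$, then \eqref{Eq weights} holds at $x$ with this $c$, and with $C$ depending only on $N_0$. Indeed, given $N'$, we use the least power of two $N\geq N'$, and for $N<N_0$ we use Cauchy--Schwarz.

The geodesic flow preserves the fibres, so $\pr(E_N)$ is covered by $O_\eps(N^{2\eps})$ balls of radius $1/N$. Hence the set of $b$ that lie in infinitely many of the sets $\pr(E_N)$ has Hausdorff dimension at most $2\eps$. Every other $b$ satisfies the conclusion of part (1). As $\eps$ is arbitrary, part (1) follows.

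By Lemma \ref{Shadowing} with $s=0$ and $R=1$, the image under $a_{\log N}$ of a ball of radius $1/N$ lies within $O(N^{-1}\log N)$ of a horocycle segment of bounded length. So $E_N$ is covered by $O_\eps(N^{1+2\eps})$ balls of radius $O(N^{-1}\log N)$. The set of points that lie in infinitely many $E_N$ thus has dimension at most $1+2\eps$, and part (2) follows.
\end{proof}

\section{Proof of Theorem \ref{Sparse}}
In this Section $g\geq3$ and $k=3g-2$. We will use that
\begin{equation}\label{Eq k}
2k\leq d,\qquad k\geq7,\qquad k>3q.
\end{equation}
Until Section \ref{Section end} we fix $z\in\cM$, and all estimates are uniform in $z$. We identify $T_z\cM$ with $\R^d$, and write $V(s)$ for the linear functional $v\mapsto V_v(s)$.

\subsection{The martingale of slopes}
For an interval $I\subset[0,1]$ with endpoints $s_0<s_1$, define the linear functional
$$\sigma_I(v)=\frac{V_v(s_1)-V_v(s_0)}{s_1-s_0}.$$
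By \eqref{Eq continuity} its norm is $O(\log(2+1/|I|))$.

\begin{Lemma}\label{Slopes}
Let $v\in T_z\cM$ and $\beta=\beta(v)$.
\begin{enumerate}
\item For $s,s'$ in the closure of $I$ we have $V_v(s')-V_v(s)=(s'-s)\sigma_I(v)+O(|I||\beta|+|I|^2|v|)$.
\item Divide $I$ into $m\geq m_0$ equal intervals $I'$. Then $\sigma_I(v)$ is the average of the numbers $\sigma_{I'}(v)$. The difference $|\sigma_{I'}(v)-\sigma_I(v)|$ is $O(m|\beta|+m|I||v|)$ for every $I'$, and is at least $c_0|\beta|$ for some $I'$.
\item If $V_v$ vanishes at three $\delta$-separated points of $[0,1]$, then $|\beta|\gg\delta^2|v|$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Write $v_I=(\beta,\zeta)$. By Lemma \ref{Growth}, $\zeta^-\ll|\beta|+|I||v|$. We have $V_{v_I}=V_{(0,\zeta)}+O(|\beta|)$. So by \eqref{Eq vertical}, $V_{v_I}$ is within $O(|\beta|+|I||v|)$ of an affine function on $[0,1]$. Together with \eqref{Eq selfsimilar} this proves (1), and (1) gives the upper bound in (2). The statement on the average is clear.

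For the lower bound, subtract from $V_{v_I}$ the affine function that agrees with it at $0$ and $1$. By \eqref{Eq vertical} the result is $V_{v'}$ for a vector $v'$ with $\beta(v')=\beta$. By Lemma \ref{Nondegenerate}, $|V_{v'}(j/m)|\geq c_0|\beta|$ for some $j$. But $V_{v'}(j/m)$ is $1/m$ times the sum of $\sigma_{I'}(v)-\sigma_I(v)$ over the first $j$ intervals $I'$. This proves (2).

In (3), write $v=(\beta,\zeta)$. The quadratic polynomial $V_{(0,\zeta)}$ is $O(|\beta|)$ at the three points, so $|\zeta|\ll\delta^{-2}|\beta|$ by Lagrange interpolation.
\end{proof}

Thus the slopes of $V_v$ on $m$-adic intervals form a martingale, which fluctuates at every step if $\beta\neq0$. We need to know that such a martingale is unlikely to be small at a given time. Sharper results are in \cite{GPZ}; we include a proof of what we use.

\begin{Lemma}\label{Martingale}
For all $Q,L\geq1$ and $\eps'>0$ there is an integer $\tau\geq1$ with the following property. Let $(M_j)_{0\leq j\leq\tau}$ be a real martingale whose increments are bounded by $Q$ and have conditional variance at least $1/Q$, and let $M_0$ be any constant. Then $\mathbb P(|M_\tau|\leq L)\leq\eps'$.
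\end{Lemma}
\begin{proof}
Condition on the past up to time $j$. Then $\mathbb EM_{j+T}^2\geq M_j^2+T/Q$, and $\mathbb EM_{j+T}^4\ll_Q(M_j^2+T)^2$ by Azuma's inequality. By the Paley--Zygmund inequality there is $c=c(Q)\in(0,1)$ such that $|M_{j+T}|\geq c\sqrt T$ with conditional probability at least $c$.

Choose $J$ with $(1-c)^J\leq\eps'/2$, and let $S\geq2$ be a large integer. Put $\tau=S^{J+1}$ and $\tau_i=\tau-S^i$. We apply the previous paragraph successively to the time intervals $[\tau_{i+1},\tau_i]$, for $i=J,\dots,1$. With probability at least $1-\eps'/2$, some $i\in[1,J]$ has $|M_{\tau_i}|\geq\frac c2S^{(i+1)/2}$. By Chebyshev's inequality, with probability at least $1-16JQ^2/(c^2S)$, every such $i$ has $|M_\tau-M_{\tau_i}|\leq\frac c4S^{(i+1)/2}$. On both events $|M_\tau|\geq cS/4$. It remains to take $S$ large.
\end{proof}

\subsection{Typical tuples}
Fix $\eps\in(0,1/20)$. Let $C_1$ be the constant, depending only on $B$, that appears in the proof of Lemma \ref{Overlap}, and fix an integer $m\geq m_0$ with $m^\eps\geq C_1$. Let $n_*$ be a large integer, and put
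$$h_*=m^{-n_*},\qquad\delta=h_*^\eps.$$
An interval of generation $r$ is a half-open $m$-adic subinterval of $[0,1)$ of length $m^{-r}$, and a cube of generation $r$ is a product of $k$ of them. Implied constants in exponents, as in $h_*^{-O(\eps)}$, depend only on $g$.

\begin{Definition}\label{Good}
Let $\mathbf s=(s_1,\dots,s_k)\in[0,1)^k$, let $r$ be an integer, and let $I_j$ be the interval of generation $r$ that contains $s_j$. We say that $r$ is \emph{good} for $\mathbf s$ if $11\eps n_*\leq r\leq(1-4\eps)n_*$, and for each $1\leq i\leq k$ there is a non-zero $v\in T_z\cM$ such that
\begin{enumerate}
\item[(a)] $V_v(s_j)=0$ for all $j$, and $\sigma_{I_j}(v)=0$ for all $j\neq i$;
\item[(b)] $|\beta(v)|\geq\delta^3|v|$;
\item[(c)] $|\sigma_{I_i}(v)|\geq m|\beta(v)|$.
\end{enumerate}
We call $\mathbf s$ \emph{typical} if all but at most $(k+16)\eps n_*$ of the generations $0\leq r<n_*$ are good for it.
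\end{Definition}

\begin{Lemma}\label{Typical}
There is $c_2=c_2(\eps)>0$ such that, for large $n_*$, the tuples that are not typical have Lebesgue measure at most $h_*^{c_2}$.
\end{Lemma}
\begin{proof}
We discard the tuples that have two coordinates within $\delta$ of each other; they have measure $O(\delta)$. Fix $i$ and the $\delta$-separated coordinates $s_j$, $j\neq i$, and let $s_i$ be uniformly random. For each $r$, the $2k-2\leq d-2$ functionals $V(s_j)$ and $\sigma_{I_j}$, $j\neq i$, vanish on some plane. Let $e_1,e_2$ be an orthonormal basis of it, and put
$$v_r(t)=V_{e_2}(t)e_1-V_{e_1}(t)e_2.$$
Then $v_r(s_i)$ satisfies (a). By Lemma \ref{Slopes} part (3), every vector $v$ in the plane has $|\beta(v)|\gg\delta^2|v|$, so (b) holds when $n_*$ is large. By Lemma \ref{Nondegenerate}, applied to $e_1$, outside an event of probability $O(n_*\delta^\alpha)$ we have
\begin{equation}\label{Eq vr}
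|v_r(s_i)|\geq\delta\quad\text{for all } r<n_*.
\end{equation}

It remains to study (c). Let $\tau$ be a constant, to be chosen in terms of $\eps$ and $m$, and let $r$ be in the range allowed by Definition \ref{Good}. Let $J$ be the interval of generation $r-\tau$ that contains $s_i$, and let $v^*$ be the value of $v_r$ at its left endpoint. For large $n_*$ we have $|J|\leq\delta^{10}$, so $|v_r(s_i)-v^*|\ll\delta^5$ by \eqref{Eq continuity}. If \eqref{Eq vr} holds then $|\beta(v_r(s_i))|\gg\delta^3$, while $\sigma_{I_i}$ has norm $O(\log(1/h_*))$. So, given \eqref{Eq vr}, the failure of (c) for $v_r(s_i)$ implies the event
$$\mathcal E_r=\{v^*\neq0\ \text{ and }\ |\sigma_{I_i}(v^*)|\leq3m|\beta(v^*)|\}.$$
This event depends only on the interval of generation $r$ that contains $s_i$. Condition on $J$. Then $v^*$ is fixed, and $|J||v^*|\leq|\beta(v^*)|$. If $v^*\neq0$, then by Lemma \ref{Slopes} part (2) the slopes of $V_{v^*}/|\beta(v^*)|$ on the successive intervals that contain $s_i$ form a martingale, with increments $O(m)$ and conditional variances at least $c_0^2/m$. By Lemma \ref{Martingale} we can choose $\tau$ so that
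$$\mathbb P(\mathcal E_r\mid J)\leq4^{-1/\eps}.$$

Fix a residue class modulo $\tau$. By successive conditioning, any $l$ given events $\mathcal E_r$ with $r$ in this class occur together with probability at most $4^{-l/\eps}$. The class has at most $n_*/\tau+1$ members. So the probability that at least $\eps n_*/\tau$ of its events occur is at most $2^{n_*/\tau+1}4^{-n_*/\tau}$. Hence fewer than $\eps n_*$ of all the $\mathcal E_r$ occur, outside an event of probability $2\tau2^{-n_*/\tau}$. We sum over $i$, and add the at most $15\eps n_*+2$ generations outside the allowed range. The Lemma follows.
\end{proof}

\begin{Lemma}\label{Overlap}
Let $\Xi>0$ and let $y$ be a linear functional on $T_z\cM$. Let $\mathcal S$ be a set of typical tuples, no two of which lie in the same cube of generation $n_*$. Suppose that for each $\mathbf s\in\mathcal S$ there are real numbers $\xi_j$ with
$$\Xi\leq|\xi_j|\leq4\Xi\quad\text{and}\quad\Big|y-\sum_{j=1}^k\xi_jV(s_j)\Big|\leq\Xi h_*\delta^{-1}.$$
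Then $|\mathcal S|\leq h_*^{-O(\eps)}$.
\end{Lemma}
\begin{proof}
Let $r$ be good for $\mathbf s\in\mathcal S$, and let $\mathbf s'\in\mathcal S$, with coefficients $\xi'_j$, lie in the same cube $I_1\times\dots\times I_k$ of generation $r$. Put $h=m^{-r}$, so that $h_*\delta^{-4}\leq h\leq\delta^3$. Fix $i$, take $v$ as in Definition \ref{Good}, and write $\beta=\beta(v)$. We evaluate the two approximations of $y$ at $v$. By (a) and (b),
$$\Big|\sum_j\xi'_j\big(V_v(s'_j)-V_v(s_j)\big)\Big|\leq2\Xi h_*\delta^{-1}|v|\leq2\Xi h|\beta|.$$
Since $h|v|\leq|\beta|$, Lemma \ref{Slopes} part (1) and (a) show that the sum on the left equals
$$\xi'_i(s'_i-s_i)\sigma_{I_i}(v)+O(\Xi h|\beta|).$$
By (c), $|s'_i-s_i|\ll h/m$, with a constant that does not depend on $m$ or $\eps$. This holds for every $i$. So at most $C_1$ of the $m^k$ children of our cube meet $\mathcal S$, where $C_1$ depends only on $B$.

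Give mass $1$ to $[0,1)^k$, and repeatedly divide the mass of each cube equally among those of its children that meet $\mathcal S$. The cube of generation $n_*$ that contains a given $\mathbf s\in\mathcal S$ receives mass at least
$$C_1^{-n_*}m^{-k(k+16)\eps n_*}\geq h_*^{\eps+k(k+16)\eps}.$$
The total mass is $1$, and the Lemma follows.
\end{proof}

\subsection{Large values of sums of plane waves}
By the spectrum of a bounded function we mean the support of its distributional Fourier transform.

\begin{Proposition}\label{Waves}
For every $\eps\in(0,1/20)$ there is $\eta\in(0,\eps]$ such that the following holds for all large $H$. Let $\nu$ be a finitely supported complex measure on $[0,1)$ with $|\nu|(I)\leq|I|+1/H$ for all intervals $I$. Let $\Xi\geq H^{-\eps}$, and for each $s$ let $\Phi_s:\R\to\mathbb C$ be a continuous function, bounded by $1$, with spectrum in $\{\Xi\leq|\xi|\leq4\Xi\}$. Put
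$$\Psi(v)=\int\Phi_s(V_v(s))\,d\nu(s).$$
Then the set of $v\in T_z\cM$ with $|v|\leq H$ and $|\Psi(v)|>H^{-\eta}$ has Lebesgue measure at most $H^{d-k+O(\eps)}$.
\end{Proposition}
\begin{proof}
Let $n_*$ be the largest integer with $h_*\geq H^{-1+\eps}$. For an interval $I$ of generation $n_*$, let $\Psi_I$ be the part of the integral that comes from $s\in I$. Then $|\Psi_I|\leq2h_*$. For a cube $\mathbf I=I_1\times\dots\times I_k$ of generation $n_*$ put $\Psi_{\mathbf I}=\prod_j\Psi_{I_j}$, so that $\Psi^k=\sum_{\mathbf I}\Psi_{\mathbf I}$. Call a cube typical if it contains a typical tuple, and choose one such tuple in it. Let $\Psi^*$ be the sum of $\Psi_{\mathbf I}$ over the typical cubes. By Lemma \ref{Typical},
$$|\Psi^k-\Psi^*|\leq2^kh_*^{c_2}\quad\text{everywhere}.$$
If $\eta$ is small enough in terms of $c_2$, then $|\Psi(v)|>H^{-\eta}$ implies $|\Psi^*(v)|\geq\frac12H^{-k\eta}$.

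Fix a Schwartz function $\chi$ on $\R^d$ with $|\chi|\geq1$ on the unit ball and with spectrum in the unit ball, and put $\chi_H(v)=\chi(v/H)$. Every $y$ in the spectrum of $\chi_H\Psi_{\mathbf I}$ is within $1/H$ of a sum $\sum_j\xi_jV(s'_j)$, where $s'_j\in I_j$ and $\Xi\leq|\xi_j|\leq4\Xi$. Let $\mathbf s$ be the tuple chosen in $\mathbf I$. By \eqref{Eq continuity}, and since $1/H\leq\Xi h_*$, for large $H$ we get
$$\Big|y-\sum_j\xi_jV(s_j)\Big|\leq O(\Xi\,\omega(h_*))+1/H\leq\Xi h_*\delta^{-1}.$$
By Lemma \ref{Overlap}, each $y$ lies in the spectrum of $\chi_H\Psi_{\mathbf I}$ for at most $h_*^{-O(\eps)}$ typical cubes. There are at most $h_*^{-k}$ cubes, so Plancherel's theorem gives
$$\int|\chi_H\Psi^*|^2\leq h_*^{-O(\eps)}\sum_{\mathbf I}\int|\chi_H\Psi_{\mathbf I}|^2\ll h_*^{-O(\eps)}\,h_*^{-k}\,h_*^{2k}H^d\leq H^{d-k+O(\eps)}.$$
We conclude by Chebyshev's inequality, as $\eta\leq\eps$.
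\end{proof}

\subsection{Conclusion of the proof}\label{Section end}
Fix a small $\eps>0$; implied constants may now depend on $\eps$ and on $(t_n)$. Let $K$ be a large power of $2$, and put
$$N=t_{2K}+1\asymp K^q,\qquad\ell=\log N,\qquad H=\min(K,N^{1/2})^{1-\eps}.$$
For $K<n\leq2K$, the points $s_n=t_n/N$ lie in $[0,1)$ and are at mutual distance $\gg1/K$. Given $f\in\cF$ and $K<K'\leq2K$, define
$$S(z)=\frac1K\sum_{K<n\leq K'}w_nf(zu_{s_n}a_\ell),\qquad z\in\cM.$$
If $x=za_\ell$, this is the average of $w_nf(xu_{t_n})$.

\begin{Lemma}\label{Deviation}
There is $\eta_1\in(0,\eps]$, independent of $f$ and $K'$, such that for large $K$ the set of $z\in\cM$ with $|S(z)|>H^{-\eta_1}$ has measure at most $H^{-k+O(\eps)}$.
\end{Lemma}
\begin{proof}
Cover $\cM$ by $O((N/H)^d)$ balls whose radius is a small constant times $H/N$. Fix one of them, with centre $z$, and parametrize its points $z'$ by $v=Nv(z')$, so that $|v|\leq H$. Put $F(t)=f(za_\ell u_t)$ for $t\in\R$. Since $H^2\leq N^{1-\eps}$, Lemma \ref{Shadowing} with $R=H$ gives
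$$S(z')=\frac1K\sum_{K<n\leq K'}w_nF\big(t_n+V_v(s_n)\big)+O(N^{-\eps/2}).$$

Let $\psi$ be a smooth function that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$, and let $F_\Xi$ be obtained from $F$ by the Fourier multiplier $\psi(\xi/\Xi)$. Then $\|F_\Xi\|_\infty\ll1$, and $F_{2\Xi}-F_\Xi$ has spectrum in $\{\Xi\leq|\xi|\leq4\Xi\}$. As $F$ is $1$-Lipschitz, $\|F-F_\Xi\|_\infty\ll1/\Xi$. By Theorem \ref{Mixing}, the integral of $F$ over any interval of length $L$ is $O(L^{1-\kappa})$, so integration by parts gives $\|F_\Xi\|_\infty\ll\Xi^\kappa$. Therefore, up to a uniform error $O(H^{-\kappa\eps})$, $F$ is a sum of $O(\log H)$ functions $F_{2\Xi}-F_\Xi$ with $\Xi\geq H^{-\eps}$.

We apply Proposition \ref{Waves} to each of them. For $\Phi_s(t)$ we take a small constant multiple of $(F_{2\Xi}-F_\Xi)(Ns+t)$. For $\nu$ we take a small constant multiple of $K^{-1}\sum w_n\delta_{s_n}$, which is allowed since $H\leq K$. Put $\eta_1=\frac12\min(\eta,\kappa\eps)$. We find that $|S(z')|\leq H^{-\eta_1}$, unless $v$ lies in a set of measure $H^{d-k+O(\eps)}$. The corresponding points $z'$ have measure $O(N^{-d}H^{d-k+O(\eps)})$. Now sum over the balls.
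\end{proof}

\begin{proof}[Proof of Theorem \ref{Sparse}]
Put $\theta=H^{-\eta_1/(d+3)}$. Let $B_K$ be the set of $b\in B$ such that
\begin{equation}\label{Eq block}
\Big|\sum_{K<n\leq K'}w_nf(xu_{t_n})\Big|>\theta K
\end{equation}
for some $x\in X_b$, some $K'\leq2K$, and some real $f\in\Lip_0(X_b)$ with $\|f\|\leq1$. At the cost of halving $\theta$ we may restrict $K'$ to $O(1/\theta)$ values. By Lemma \ref{Observables}, there are $O(\theta^{-d-1})$ functions $S$ as above with the following property: if $K$ is large and $b\in B_K$, then one of them satisfies $|S(z)|\geq2H^{-\eta_1}$ at some $z\in X_b$.

By Lemma \ref{Growth}, $S$ is $O(N)$-Lipschitz. So $|S|>H^{-\eta_1}$ on a subset of the three dimensional fibre $X_b$ of measure $\gg(NH^{\eta_1})^{-3}$. By Lemma \ref{Deviation} and Fubini's theorem, the outer measure of $B_K$ is
$$\ll\theta^{-d-1}(NH^{\eta_1})^3H^{-k+O(\eps)}\ll N^3H^{-k+O(\eps)}.$$
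Now $H\asymp N^{(1-\eps)\min(1/q,\,1/2)}$, and $k\min(1/q,1/2)>3$ by \eqref{Eq k}. So if $\eps$ was chosen small enough, the last bound is at most a negative power of $K$. By the Borel--Cantelli lemma, almost every $b\in B$ lies in only finitely many of the sets $B_K$. For such $b$, \eqref{Eq block} fails for all large powers of two $K$ and all $x$, $K'$ and $f$. Since $\theta$ is also at most a negative power of $K$, summing over dyadic blocks completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AW} A. Algom and Z. Wang, \emph{Arbitrarily slow decay in the M\"obius disjointness conjecture}, arXiv:2202.09491.
\bibitem{Bou} J. Bourgain, \emph{Pointwise ergodic theorems for arithmetic sets}, Publ. Math. IH\'ES 69 (1989).
\bibitem{BSZ} J. Bourgain, P. Sarnak and T. Ziegler, \emph{Disjointness of Moebius from horocycle flows}, in: From Fourier analysis and number theory to Radon transforms and geometry, Springer, 2013.
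\bibitem{Bur} M. Burger, \emph{Horocycle flow on geometrically finite surfaces}, Duke Math. J. 61 (1990).
\bibitem{Cha} J. Chaika, \emph{Every ergodic transformation is disjoint from almost every interval exchange transformation}, Ann. of Math. 175 (2012).
\bibitem{Cor} A. C\'ordoba, \emph{Geometric Fourier analysis}, Ann. Inst. Fourier 32 (1982).
\bibitem{FFT} L. Flaminio, G. Forni and J. Tanis, \emph{Effective equidistribution of twisted horocycle flows and horocycle maps}, Geom. Funct. Anal. 26 (2016).
\bibitem{FKR} G. Forni, A. Kanigowski and M. Radziwi\l\l, \emph{Horocycle flow at product of two primes}, preprint, 2024.
\bibitem{Fur} H. Furstenberg, \emph{The unique ergodicity of the horocycle flow}, Lecture Notes in Math. 318, Springer, 1973.
\bibitem{GPZ} O. Gurel-Gurevich, Y. Peres and O. Zeitouni, \emph{Localization for controlled random walks and martingales}, Electron. Commun. Probab. 19 (2014).
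\bibitem{KLR} A. Kanigowski, M. Lema\'nczyk and M. Radziwi\l\l, \emph{Prime number theorem for analytic skew products}, Ann. of Math. 199 (2024).
\bibitem{KR} A. Kanigowski and M. Radziwi\l\l, \emph{Density of orbits of horocycle flows at sub-quadratic polynomial times}, preprint.
\bibitem{Kat} A. Katz, \emph{On mixing and sparse ergodic theorems}, J. Mod. Dyn. 17 (2021).
\bibitem{LMW} E. Lindenstrauss, A. Mohammadi and Z. Wang, \emph{Effective equidistribution for some one parameter unipotent flows}, arXiv:2211.11099.
\bibitem{Mak} N. G. Makarov, \emph{Probability methods in the theory of conformal mappings}, Leningrad Math. J. 1 (1990).
\bibitem{Mar} G. Margulis, \emph{Problems and conjectures in rigidity theory}, in: Mathematics: frontiers and perspectives, Amer. Math. Soc., 2000.
\bibitem{McM} C. T. McMullen, \emph{Thermodynamics, dimension and the Weil--Petersson metric}, Invent. Math. 173 (2008).
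\bibitem{Rat1} M. Ratner, \emph{Horocycle flows, joinings and rigidity of products}, Ann. of Math. 118 (1983).
\bibitem{Rat2} M. Ratner, \emph{The rate of mixing for geodesic and horocycle flows}, Ergodic Theory Dynam. Systems 7 (1987).
\bibitem{Sar} P. Sarnak, \emph{Three lectures on the M\"obius function, randomness and dynamics}, IAS lecture notes, 2010.
\bibitem{SU} P. Sarnak and A. Ubis, \emph{The horocycle flow at prime times}, J. Math. Pures Appl. 103 (2015).
\bibitem{Sha} N. A. Shah, \emph{Limit distributions of polynomial trajectories on homogeneous spaces}, Duke Math. J. 75 (1994).
\bibitem{TV} J. Tanis and P. Vishe, \emph{Uniform bounds for period integrals and sparse equidistribution}, Int. Math. Res. Not. (2015).
\bibitem{Ven} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. 172 (2010).
\bibitem{Weil1} A. Weil, \emph{On discrete subgroups of Lie groups}, Ann. of Math. 72 (1960).
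\bibitem{Weil2} A. Weil, \emph{Remarks on the cohomology of groups}, Ann. of Math. 80 (1964).
\bibitem{Wie} M. Wierdl, \emph{Pointwise ergodic theorem along the prime numbers}, Israel J. Math. 64 (1988).
\end{thebibliography}

\end{document}
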